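# Lowest Terms of Pfaffians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multiply each term of a Pfaffian by a bounded-degree polynomial function of the corresponding perfect matching. We show that the lowest order occurring in the resulting sum can be found in deterministic polynomial time, if each variable occurs boundedly often and the Pfaffian itself has order zero at a known point. This gives deterministic polynomial-time algorithms for the shortest two disjoint paths problem, for the shortest even directed cycle problem, and for minimum-weight matchings with sign or congruence constraints. The paper ends with a short account of earlier work.

**0. Definitions.** We use the notation of Knuth [13]. Let $f$ be a skew-symmetric matrix with zero diagonal, indexed by the letters of a word $\gamma$. Its Pfaffian $f[\gamma]$ is the sum of $s(\gamma,\mu)\,\Pi f[\mu]$ over the perfect matchings $\mu$ of $\gamma$, where $s(\gamma,\mu)$ is the sign of $\mu$ and $\Pi f[\mu]$ is the product of its entries.

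Let $q$ be a polynomial in indeterminates $\chi_{uv}$, one for each unordered pair of letters. Write $q(\mu)$ for its value when $\chi_{uv}$ is 1 on the pairs of $\mu$ and 0 elsewhere. Our subject is the sum
$$f_q=\sum_\mu q(\mu)\,s(\gamma,\mu)\,\Pi f[\mu].\tag{0.0}$$

Fix a field $\mathbb F$, either finite or the rationals. The entries of $f$ will be polynomials over $\mathbb F$ in $z,x_1,\dots,x_m$, of total degree at most 1 in the $x$'s. The variable $z$ records weights. The *order* $\nu(P)$ of a polynomial is the least exponent of $z$ in it, with $\nu(0)=\infty$. A matrix is *read-$k$* if each $x_j$ occurs in at most $k$ entries. A point $a\in\mathbb F^m$ is *regular* for a matrix if the determinant at $a$ has order 0.

**Theorem 1.** *Fix $k$ and $d$. Given a read-$k$ matrix $f$, a regular point for $f$, and a polynomial $q$ over $\mathbb F$ of degree at most $d$, we can compute $\nu(f_q)$ in deterministic polynomial time. Exponents of $z$ are written in unary.*

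Sections 1–4 prove this theorem, and sections 5 and 6 apply it.

The proof takes place in fields with a real valuation $\nu$ that is trivial on the prime field. An element is *integral* if $\nu\ge0$ and a *unit* if $\nu=0$. To adjoin an indeterminate $\xi$ *with weight* $\omega$ is to extend the valuation by
$$\nu\Bigl(\sum_i c_i\xi^i\Bigr)=\min_i\,\bigl(\nu(c_i)+i\omega\bigr).\tag{0.1}$$
The weight is 0 unless another is named.

An *array* on a finite set $J$ is a matrix $A$ with integral entries, divided into $k\times k$ blocks $A_{ij}$ for $i,j\in J$. For $T\subseteq J$, let $A_T$ be the array of blocks with $i,j\in T$.

**1. The basic identity.** Given $y=(y_j)_{j\in J}$, let $Y$ be the block diagonal matrix with blocks $y_jI$, and put
$$\begin{gathered}\Delta_A(y)=\det(I+YA),\qquad H_A(y)=(I+YA)^{-1}Y,\\ A^y=A(I+YA)^{-1}=A-A\,H_A(y)\,A.\end{gathered}\tag{1.0}$$
We write $A^S$ for $A^y$ when the $y_j$ are indeterminates for $j\in S$ and zero for $j\notin S$. In that case $\Delta_A$ has integral coefficients and constant term 1. So it is a unit, and $A^S$ is again an array. Moreover $H_A$ vanishes outside $S\times S$, and both $\Delta_A$ and $H_A$ depend only on $A_S$.

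Multiplying out shows that
$$I+(Y+Y')A=(I+Y'A^y)(I+YA).\tag{1.1}$$
Hence $(A^y)^{y'}=A^{y+y'}$, and
$$\begin{aligned}\Delta_{A^y}(y')&=\Delta_A(y+y')/\Delta_A(y),\\ H_{A^y}(y')&=(I+YA)\bigl(H_A(y+y')-H_A(y)\bigr)(I+AY).\end{aligned}\tag{1.2}$$
The second line holds because the difference in its middle equals $(I+(Y+Y')A)^{-1}Y'(I+AY)^{-1}$.

For each $r\ge1$ fix an integer $t=t(r)$ such that
$$(2+t+k^2t^2)^r<2^t.\tag{1.3}$$
Let $B$ be an array on a set $T$ of size $t$. Its *generators* are the polynomials $1$, the $y_j$ for $j\in T$, $\Delta_B(y)$, and the entries of $\Delta_B(y)H_B(y)$. Let $e_1(B,y),e_2(B,y),\dots$ be the products of $r$ generators, and let $V_r(B)$ be their linear span. By (1.3) there are fewer than $2^t$ products.

The coefficients of the $e_i$ form a matrix $M(B)$, with a row for each product and a column for each monomial in $y$. Its entries are fixed integer polynomials in the entries of $B$. Let $\mathcal W_r$ be the finite set of nonzero minors of $M$, regarded as polynomials over the prime field.

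Call $B$ *pinched* if some $\varphi\in V_r(B)$ satisfies
$$\nu(\varphi|_{y_j=0})>\nu(\varphi)\qquad\text{for all }j\in T.\tag{1.4}$$
This says that every term of $\varphi$ with least valuation is divisible by $\prod_{j\in T}y_j$.

**Lemma 1.** *The numbers $\nu(W(B))$, for $W\in\mathcal W_r$, determine whether $B$ is pinched.*

**Proof.** They determine the rank $\rho$ of $M(B)$. Choose a $\rho\times\rho$ minor of least valuation, and recombine its rows so that its columns form an identity matrix. By Cramer's rule we get a basis of $V_r(B)$ with integral coefficients. The elements of valuation 0 are the integral combinations of this basis in which some coefficient is a unit.

Now discard the columns whose monomials are divisible by $\prod y_j$. The array is pinched exactly when the residues of the basis vectors become linearly dependent. That happens exactly when every $\rho\times\rho$ minor in the chosen rows and the remaining columns has valuation greater than the least. □

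**Lemma 2.** *The array $B^T$ is never pinched.*

**Proof.** The indeterminates $y$ now belong to the ground field, so we write the elements of $V_r(B^T)$ in new variables $y'$. Suppose $\varphi(y')$ satisfies (1.4). By (1.2), each generator for $B^T$ is a linear combination of the generators for $B$ evaluated at $y+y'$. Thus $\varphi=\psi(y,y+y')$, where
$$\psi(y,w)=\sum_i c_i(y)\,e_i(B,w).\tag{1.5}$$
After scaling, we may assume that the $c_i$ are polynomials and that $\nu(\psi)=0$. The residue of $\psi$ is then a nonzero polynomial divisible by every $w_j-y_j$.

Take $2t$ new indeterminates $u_j,u'_j$, and let $y$ and $w$ range over $\prod_j\{u_j,u'_j\}$. The values $\psi(y,w)$ form a $2^t\times2^t$ matrix. An entry has nonzero residue exactly when $y$ and $w$ differ in every coordinate. There is one such entry in each row and each column, so the determinant is a unit. But (1.5) shows that the rank is less than $2^t$. □

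**2. Stability and noise.** A *position* is a quadruple $\pi=(i,j,\kappa,\lambda)$, with positive integer *subscripts* $i,j$ and with $1\le\kappa,\lambda\le k$. Let $R$ be the polynomial ring over the prime field in variables $X_\pi$. Let $R_t$ be the subring generated by the variables with subscripts at most $t$. We regard $\mathcal W_r$ as a subset of $R_{t(r)}$.

Suppose $p\in R_t$, and let $\alpha=j_1\dots j_t$ be a word of distinct elements of $J$. Then $p[\alpha](A)$ denotes the value of $p$ when $X_{(a,b,\kappa,\lambda)}$ is the $(\kappa,\lambda)$ entry of $A_{j_aj_b}$. An increasing map $\sigma$ of the positive integers acts on subscripts, and $(\sigma p)[\alpha]=p[\alpha']$ for a subword $\alpha'$ of $\alpha$. The Hasse derivatives of $p$ are defined by $p(X+\xi)=\sum_\delta\partial^\delta p(X)\,\xi^\delta$.

Fix finite sets $P_1\subseteq P_2\subseteq\cdots$ with union $R\setminus\{0\}$, such that the members of $P_r$ lie in $R_r$ and have degree at most $r$. Setting some of the $y_j$ to zero cannot decrease a valuation, so we always have
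$$\nu\bigl(p[\alpha](A^S)\bigr)\le\nu\bigl(p[\alpha](A)\bigr).\tag{2.0}$$
Call $A$ *$n$-stable* if equality holds for all $p\in P_n$, all $\alpha$, and all $S$ with $|S|\le n$. Call $A$ *$c$-generic* if equality holds for all $p\in P_c$, all $\alpha$, and all $S$.

We want to prove that enough stability forces genericity. The obstacle is that more and more complicated polynomials may detect deeper and deeper cancellations. We therefore add noise that hides everything below a chosen depth.

Let $\Xi$ be a matrix of new indeterminates, of the same size as $A$, each with weight $\omega\ge0$. For $p\ne0$ put
$$\nu_{S,\omega}(p[\alpha])=\nu\bigl(p[\alpha]((A+\Xi)^S)\bigr).\tag{2.1}$$
The quantity being valued is a nonzero polynomial in $y$ and $\Xi$, divided by a power of the unit $\Delta_{A+\Xi}$. So (2.1) is finite and nonincreasing in $S$. As a function of $\omega$ it is continuous, nondecreasing, and linear on finitely many pieces. When $S$ is empty,
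$$\nu_{\emptyset,\omega}(p[\alpha])=\min_\delta\,\bigl(\nu(\partial^\delta p[\alpha](A))+\omega|\delta|\bigr).\tag{2.2}$$

Say that $S$ is an *$(r,\omega)$-witness* if $\nu_{S,\omega}(p[\alpha])<\nu_{\emptyset,\omega}(p[\alpha])$ for some $p\in P_r$ and some $\alpha$. The *threshold* $\omega_r(S)$ is the infimum of such $\omega$, or $\infty$ if there are none. It is nonincreasing in $r$ and in $S$.

**Lemma 3.**

(a) *If $\omega_r(S)$ is finite, then $S$ is not an $(r,\omega)$-witness at $\omega=\omega_r(S)$, but it is one for all slightly larger $\omega$.*

(b) *If $A$ is not $c$-generic, then $\omega_c(J)$ is finite.*

(c) *Suppose $A$ is $n$-stable, $|S|\le n$, and all nonzero Hasse derivatives of $p$ lie in $P_n$. Then $\nu_{S,\omega}(p[\alpha])=\nu_{\emptyset,\omega}(p[\alpha])$ for all $\omega$.*

**Proof.** (a) At $\omega=0$ the value (2.2) is 0, since some derivative of $p$ is a nonzero constant. The value (2.1) is never negative. So there is no witness at $\omega=0$, and the rest follows from continuity and piecewise linearity.

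(b) Take $p[\alpha]$ for which (2.0) is strict with $S=J$, and take $\omega$ larger than the left side of (2.0). That left side is at least $\nu_{J,\omega}(p[\alpha])$, and it is smaller than every term of (2.2).

(c) The entries of
$$(A+\Xi)^S-A^S=(I+AY)^{-1}\,\Xi\,\bigl(I+Y(A+\Xi)\bigr)^{-1}$$
have valuation at least $\omega$. Taylor expansion about $A^S$ therefore bounds (2.1) below by $\min_\delta\bigl(\nu(\partial^\delta p[\alpha](A^S))+\omega|\delta|\bigr)$. By stability, this bound equals (2.2). □

Order the positions lexicographically, and use that order to compare monomials $\xi^\delta$ lexicographically. Increasing maps $\sigma$ preserve both orders. Among the $\delta$ that attain the minimum in (2.2), take those of least degree, and among those take the lexicographically first. The resulting $\xi^\delta$ is the *leading monomial* $\operatorname{lm}_\omega(p[\alpha])$. It has four properties.

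1. Its degree cannot decrease when $\omega$ decreases. For fixed $p[\alpha]$, the degree determines the monomial.
2. It does not change when $\omega$ is increased slightly.
3. It is multiplicative. If several polynomials have distinct leading monomials, the value of $\nu_{\emptyset,\omega}$ on their sum is the least of its values on the summands.
4. If it equals $\xi^\delta$ with $\delta_\pi>0$, and if $\delta'$ is $\delta$ with component $\pi$ replaced by 0, then $\operatorname{lm}_\omega(\partial^{\delta'}p[\alpha])=\xi_\pi^{\delta_\pi}$.

The first three are immediate. For the fourth, the expansion of $\partial^{\delta'}p$ consists of the terms of the expansion of $p$ that are divisible by $\xi^{\delta'}$, each divided by $\xi^{\delta'}$ and multiplied by a product of binomial coefficients. That product is zero or a unit, and it is 1 for the leading term.

The next lemma passes information from a few polynomials to another. Divide the positions of $R_t$ into *free* and *bound* ones, and choose a polynomial $g_\pi\in R_t$ for each bound $\pi$. Let $W\in R_t$ be nonzero. Together, $W$, the $g_\pi$ and the free variables outnumber the variables of $R_t$, so they are algebraically dependent. Thus there is a relation
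$$\sum_{i,\delta}h_{i\delta}\,g^\delta\,W^i=0,\tag{2.3}$$
where $g^\delta=\prod_\pi g_\pi^{\delta_\pi}$, and the $h_{i\delta}$ are polynomials in the free variables, not all zero.

**Lemma 4.** *Fix $S$, $\omega$, and a word $\alpha$ of length $t$ at which all polynomials are evaluated. Suppose that each $\operatorname{lm}_\omega(g_\pi)$ is a positive power of $\xi_\pi$, and that $\operatorname{lm}_\omega(h_{i\delta})=1$ for each nonzero $h_{i\delta}$. If $\nu_{S,\omega}$ and $\nu_{\emptyset,\omega}$ agree on the $g_\pi$ and the nonzero $h_{i\delta}$, then they agree on $W$.*

**Proof.** Define $w_\theta$ as in (2.1), but give the $y_j$ weight $\theta\ge0$. For each nonzero polynomial, $w_\theta$ is continuous and nondecreasing in $\theta$. It equals $\nu_{S,\omega}$ at $\theta=0$, and it equals $\nu_{\emptyset,\omega}$ for large $\theta$. So $w_\theta$ is constant on the $g_\pi$ and the $h_{i\delta}$.

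Put $Q_i=\sum_\delta h_{i\delta}g^\delta$. The nonzero summands of $Q_i$ have distinct leading monomials. By property 3,
$$\nu_{\emptyset,\omega}(Q_i)=\min_\delta\nu_{\emptyset,\omega}(h_{i\delta}g^\delta)=\min_\delta w_\theta(h_{i\delta}g^\delta)\le w_\theta(Q_i)\le\nu_{\emptyset,\omega}(Q_i).$$
Hence $c_i=w_\theta(Q_i)$ does not depend on $\theta$, and at least one $c_i$ is finite.

Since $\sum_i Q_iW^i=0$, the minimum of $c_i+i\,w_\theta(W)$ is attained at least twice. This leaves only finitely many possible values for $w_\theta(W)$. A continuous function with finitely many values is constant. □

**3. From stable arrays to generic arrays.** We can now prove the central result.

**Theorem 2.** *For every $k$ and $c$, and every characteristic, there is an $n$ such that all $n$-stable arrays are $c$-generic.*

**Proof.** We begin by defining integers $c=r_1<r_2<\cdots$. Given $r=r_i$, let $t=t(r)$. Consider all ways to choose a polynomial $W\in\mathcal W_r$, a set of bound positions in $R_t$, and polynomials $g_\pi\in R_t$ of the form $\sigma g$ with $g\in P_r$. There are finitely many choices. Fix a relation (2.3) for each. Then take $r_{i+1}>\max(r,t)$ so large that $P_{r_{i+1}}$ contains $\mathcal W_r$ and all the nonzero coefficients $h$ of these relations.

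*Nested witnesses.* Suppose the theorem is false. For each $\ell$ choose an $n$-stable array $A$ that is not $c$-generic, with $n\ge r_\ell$ very large in terms of $\ell$. In particular, let $P_n$ contain all nonzero Hasse derivatives of the members of $P_{r_\ell}$.

Put $S_0=J$. For $1\le i\le\ell$, let $\omega_i=\omega_{r_i}(S_{i-1})$, and let $S_i$ be a minimal subset of $S_{i-1}$ with $\omega_{r_i}(S_i)=\omega_i$. By Lemma 3(b) and the monotonicity of thresholds,
$$\infty>\omega_1\ge\omega_2\ge\cdots\ge\omega_\ell.\tag{3.0}$$
Lemma 3(c) shows that $|S_\ell|>n$.

Color each $\ell$-subset of $S_\ell$, written as an increasing word $\beta$, by the list of all $\operatorname{lm}_{\omega_j}(p[\beta])$ with $p\in P_\ell$ and $j\le\ell$. The number of colors is bounded in terms of $\ell$. If $n$ is large enough, Ramsey's theorem gives a word $\alpha_\ell$ of $2\ell$ letters from $S_\ell$ whose subwords of length $\ell$ all have the same color.

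*Passage to the limit.* For given $p\neq0$ and $j$, only finitely many monomials can occur as $\operatorname{lm}_{\omega_j}(p[\alpha_\ell])$. By a diagonal argument, we may restrict $\ell$ to an infinite set along which each of them is eventually constant. Call the limit $\operatorname{lm}_j(p)$. The choice of $\alpha_\ell$ ensures that
$$\operatorname{lm}_j(\sigma p)=\sigma\operatorname{lm}_j(p)\tag{3.1}$$
for every increasing $\sigma$, because any fixed part of $\sigma$ extends to an increasing map from $\{1,\dots,\ell\}$ to $\{1,\dots,2\ell\}$ when $\ell$ is large.

By (3.0) and property 1, the degree of $\operatorname{lm}_j(p)$ is nondecreasing in $j$. It is at most $\deg p$. So $\operatorname{lm}_j(p)$ is eventually constant, and we call its final value $\operatorname{lm}(p)$.

Declare a position $\pi$ to be *bound in $R_t$* if some $g\in R_t$ has $\operatorname{lm}(g)$ equal to a positive power of $\xi_\pi$, and *free* otherwise. By property 4, no free position occurs in $\operatorname{lm}(p)$ for any nonzero $p\in R_t$. Consequently every nonzero polynomial $h$ in the free variables has $\operatorname{lm}(h)=1$. Since the degrees are nondecreasing,
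$$\operatorname{lm}_j(h)=1\qquad\text{for all }j.\tag{3.2}$$

A position $(i,j,\kappa,\lambda)$ of $R_t$ is described by its *type*, consisting of $\kappa$, $\lambda$ and the sign of $i-j$, together with three counts. These are the numbers of subscripts in $\{1,\dots,t\}$ before, between, and after $i$ and $j$. By (3.1), a bound position remains bound when any count is increased. Dickson's lemma says that a subset of $\mathbb N^3$ has finitely many minimal elements, and there are finitely many types. So there is a finite set $G\subset R$ with this property: for every $t$ and every $\pi$ bound in $R_t$, some $g_\pi\in R_t$ of the form $\sigma g$, with $g\in G$, has $\operatorname{lm}(g_\pi)$ equal to a positive power of $\xi_\pi$.

*Choice of a stage.* Choose $i$ so large that $G\subseteq P_{r_i}$ and $\operatorname{lm}_i(g)=\operatorname{lm}(g)$ for all $g\in G$. Put $r=r_i$ and $t=t(r)$. For each $W\in\mathcal W_r$, take the relation (2.3) that was fixed for these bound positions and these $g_\pi$.

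Only finitely many polynomials $g_\pi$ and $h$ are now involved. Choose $\ell>\max(i,t)$ so large that their leading monomials at $\omega_i$ and $\omega_{i+1}$ have reached their limits. Let $\alpha$ be the first $t$ letters of $\alpha_\ell$, let $T$ be the set of these letters, and let $S=S_i\supseteq T$.

Finally choose $\omega$ slightly larger than $\omega_i$. Then $S$ is an $(r,\omega)$-witness, and no proper subset of $S$ is one. Also $\operatorname{lm}_\omega(g_\pi[\alpha])$ is a positive power of $\xi_\pi$, and $\operatorname{lm}_\omega(h[\alpha])=1$.

*The minors do not change.* The set $S\setminus T$ is not an $(r,\omega)$-witness, so $\nu_{S\setminus T,\omega}$ and $\nu_{\emptyset,\omega}$ agree on each $g_\pi[\alpha]$.

They also agree on each $h[\alpha]$. Indeed, $h\in P_{r_{i+1}}$, and by Lemma 3(a) the set $S$ is not an $(r_{i+1},\omega_{i+1})$-witness. Hence (3.2) and $\omega_{i+1}\le\omega$ give
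$$\nu(h[\alpha](A))=\nu_{\emptyset,\omega_{i+1}}(h[\alpha])=\nu_{S,\omega_{i+1}}(h[\alpha])\le\nu_{S\setminus T,\omega}(h[\alpha])\le\nu_{\emptyset,\omega}(h[\alpha])\le\nu(h[\alpha](A)).$$
Lemma 4 and Lemma 3(c) now yield
$$\nu_{S\setminus T,\omega}(W[\alpha])=\nu_{\emptyset,\omega}(W[\alpha])=\nu_{T,\omega}(W[\alpha])\qquad\text{for all }W\in\mathcal W_r.\tag{3.3}$$
Put $C=(A+\Xi)^{S\setminus T}$. Lemma 2 says that $((A+\Xi)_T)^T$ is not pinched. By (3.3) and Lemma 1, neither is $C_T$.

*The contradiction.* Let $p\in P_r$ and the word $\beta$ show that $S$ is an $(r,\omega)$-witness. Let $y$ consist of indeterminates $y_j$ for $j\in T$, and put
$$\varphi(y)=\Delta_C(y)^r\,p[\beta](C^y).$$
By (1.0), each entry of $\Delta_C\,C^y$ is a linear combination of generators for $C_T$. Therefore $\varphi\in V_r(C_T)$.

Since $C^y=(A+\Xi)^S$, we have $\nu(\varphi)=\nu_{S,\omega}(p[\beta])$. For $j\in T$, the minimality of $S$ gives
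$$\nu(\varphi|_{y_j=0})=\nu_{S\setminus\{j\},\omega}(p[\beta])=\nu_{\emptyset,\omega}(p[\beta])>\nu(\varphi).$$
Thus $C_T$ is pinched, which is a contradiction. □

**4. The algorithm.** Consider an $N\times N$ matrix
$$L(x)=L_0+\sum_{j=1}^m x_jU_jV_j,\tag{4.0}$$
where $U_j$ is $N\times k$, $V_j$ is $k\times N$, and all coefficients lie in $\mathbb F[z]$. Every read-$k$ matrix can be written in this way. Let $\mathcal F_r$ be the span over $\mathbb F(z)$ of the products of at most $r$ factors, each of which is some $x_j$, or $\det L(x)$, or an entry of $\operatorname{adj}L(x)$. We enlarge $\mathbb F$ when it is finite and has too few elements; an extension of logarithmic degree will suffice.

**Theorem 3.** *Fix $k$ and $r$. Given $L$ and a regular point, we can construct in deterministic polynomial time a list of points $b$ such that*
$$\nu(F)=\min_b\nu(F(b))\qquad\text{for all }F\in\mathcal F_r.\tag{4.1}$$

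**Proof.** Let $U$ and $V$ be the block row and block column formed from the $U_j$ and $V_j$. At a regular point $a$, the matrix $A(a)=VL(a)^{-1}U$ is an array on $J=\{1,\dots,m\}$. Writing $A=A(a)$, we have the standard update formulas
$$\begin{aligned}\det L(a+y)&=\det L(a)\,\Delta_A(y),\\ L(a+y)^{-1}&=L(a)^{-1}-L(a)^{-1}U\,H_A(y)\,VL(a)^{-1}.\end{aligned}\tag{4.2}$$
In particular, $A(a+y)=A^y$. Choose $c$ with $\mathcal W_r\subseteq P_c$, and let $n$ be supplied by Theorem 2. These constants do not depend on the input.

We first find a regular point whose array is $n$-stable. Consider the polynomials
$$\Phi_{p,\alpha}=(\det L(x))^n\,p[\alpha](A(x)),\qquad p\in P_n,\quad|\alpha|\le n.$$
Their number and their degrees are polynomially bounded. Let $D$ bound their degrees in $z$. The *cost* of a regular point $a$ is the sum of $\min(\nu(\Phi_{p,\alpha}(a)),D+1)$ over all $p$ and $\alpha$. Fix a set $\Omega\subseteq\mathbb F$ of polynomial size, consisting of small integers if $\mathbb F$ is the rationals. Take $|\Omega|$ larger than $rN$, and larger than the sum of the $x$-degrees of $\det L$ and all the $\Phi_{p,\alpha}$.

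Suppose $A(a)$ is not $n$-stable, because of a set $S$ with $|S|\le n$. Let the coordinates in $S$ vary, and take the lowest $z$-coefficient of $\det L$ and of each $\Phi_{p,\alpha}$ that does not vanish identically. The product of these coefficients is nonzero for some assignment from $\Omega^S$. That assignment gives a regular point at which no term of the cost has increased and at least one has decreased.

So we repeatedly try all ways to give at most $n$ coordinates new values from $\Omega$, and move to a regular point of smaller cost whenever one exists. Each round takes polynomial time, and the cost is a polynomially bounded nonnegative integer. We stop at a point $a$ whose array $A$ is $n$-stable, hence $c$-generic. The list consists of all points obtained from $a$ by giving fewer than $t=t(r)$ coordinates values from $\Omega$.

To verify (4.1), let $F\in\mathcal F_r$ be nonzero. Write $a^S$ for $a$ with indeterminates $y_j$ added to the coordinates in $S$. Let $S$ be minimal with $\nu(F(a^S))=\nu(F)$.

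Suppose $S$ contains a set $T$ of size $t$. Apply (4.2) at the point $a^{S\setminus T}$. It shows that $F(a^S)$, as a polynomial in the $y_j$ for $j\in T$, lies in $V_r((A^{S\setminus T})_T)$. By the minimality of $S$, it satisfies (1.4). But $A$ is $c$-generic, so each member of $\mathcal W_r$ has the same valuation on $(A^{S\setminus T})_T$, on $A_T$, and on $(A_T)^T$. This contradicts Lemmas 1 and 2.

Therefore $|S|<t$. The lowest $z$-coefficient of $F(a^S)$ has degree at most $rN$, so it is nonzero at some point of the list. No point with coordinates in $\mathbb F$ can give an order below $\nu(F)$. □

**Proof of Theorem 1.** We may assume that $d\ge1$. Let $\beta$ be a word of $2n$ distinct letters of $\gamma$, with $1\le n\le d$. The Pfaffian law of complementaries [13, (2.8)] states that
$$f[\gamma\backslash\beta]\,f[\gamma]^{n-1}=\sum\pm f[\gamma\backslash u_1v_1]\cdots f[\gamma\backslash u_nv_n],\tag{4.3}$$
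summed over the perfect matchings $u_1v_1\dots u_nv_n$ of $\beta$. Cayley's formulas [13, §6] say that $\det f=f[\gamma]^2$, and that the off-diagonal entries of $\operatorname{adj}f$ are $\pm f[\gamma]\,f[\gamma\backslash uv]$. So $f[\gamma]^{2d-1}f[\gamma\backslash\beta]$ is a linear combination of products of $n$ entries of $\operatorname{adj}f$ and $d-n$ copies of $\det f$. This also holds for $n=0$.

If the letters of $\beta$ are grouped into pairs, the terms of $f[\gamma]$ containing all those pairs sum to $\pm\Pi f[\beta]\,f[\gamma\backslash\beta]$. The polynomial $f_q$ is a linear combination of such sums, one for each monomial of $q$. Taking $L=f$, we conclude that
$$F=f[\gamma]^{2d-1}f_q\in\mathcal F_{2d}.$$
The same expression lets us evaluate $F$ at any point in polynomial time. Since a regular point exists, $\nu(f[\gamma])=0$, and so $\nu(F)=\nu(f_q)$. Theorem 3 completes the proof. □

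**5. Applications to matchings.** From now on, weights and lengths are integers written in unary.

**Corollary 1.** *Fix $d$. Suppose a graph has nonnegative edge weights and a perfect matching of weight zero. Given $q$ of degree at most $d$, we can find in deterministic polynomial time a lightest perfect matching $\mu$ with $q(\mu)\ne0$, or determine that none exists. The same holds for bipartite graphs with arbitrary weights.*

**Proof.** Find a perfect matching $\mu_0$ of weight zero. For each edge $uv$ with $u<v$ and weight $w$, put $f[uv]=z^wx_{uv}$. This matrix is read-2, and the incidence vector of $\mu_0$ is a regular point. Different matchings give different monomials, so $\nu(f_q)$ is the required minimum weight.

To find a matching, delete edges outside $\mu_0$ one at a time whenever the minimum is unaffected. The remaining edges outside $\mu_0$ belong to every optimal matching that survives, and the edges of $\mu_0$ on the uncovered vertices complete it.

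In a bipartite graph with a perfect matching, subtract an optimal integral dual solution of the assignment problem from the weights. All weights become nonnegative, the minimum becomes zero, and every perfect matching changes by the same amount. □

For example, give the edges labels modulo a fixed prime power $p^a$. By Lucas's theorem, $\binom{N}{p^a-1}$ is nonzero modulo $p$ exactly when $N\equiv-1\pmod{p^a}$. Let $N$ be the sum of the labels in $\mu$ plus a suitable nonnegative constant. The binomial coefficient is then an elementary symmetric function of degree $p^a-1$ in the $\chi_{uv}$, repeated according to their labels, together with some 1's. So Corollary 1, over the field of $p$ elements, finds a lightest perfect matching whose label sum has any prescribed residue.

For another example, orient the edges. The sign of a matching is determined by the parity of its number of crossing pairs plus its number of backward edges. This is a quadratic polynomial in $\chi$ modulo 2, so we can find a lightest matching of either sign. When all weights are zero, this tests whether an orientation is Pfaffian. By the reduction of Vazirani and Yannakakis [22], it also tests whether a graph has a Pfaffian orientation.

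**6. Applications to paths and cycles.** Determinants are bipartite Pfaffians [13, §3], and we now use them over the field of two elements. Let $L$ be an $N\times N$ read-$k$ matrix with $L(0)=I$. For a permutation $\sigma$, let $\chi_{ij}$ be 1 if $\sigma(i)=j$ and 0 otherwise. Theorem 1, applied to $\left(\begin{smallmatrix}0&L\\-L^{\mathsf T}&0\end{smallmatrix}\right)$, computes the order of
$$L_q=\sum_\sigma q(\sigma)\prod_iL_{i\sigma(i)}\tag{6.0}$$
whenever $q$ has bounded degree in the $\chi_{ij}$. The number of inversions,
$$\operatorname{inv}(\sigma)=\sum_{i<i',\ j>j'}\chi_{ij}\chi_{i'j'},$$
has degree 2. Modulo 2 it equals $N$ plus the number of cycles of $\sigma$.

In each of the next three results, edge lengths are nonnegative. The proofs compute the optimal length. An optimal solution is then what remains after deleting edges one at a time whenever the optimum is unaffected.

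**Corollary 2.** *A shortest directed cycle with an even number of arcs can be found in deterministic polynomial time.*

**Proof.** Discard loops. Put $L_{uu}=1$, and put $L_{uv}=z^wx_{uv}$ for each arc $uv$ of length $w$. Let $q=\operatorname{inv}$. Different permutations give different monomials, so $\nu(L_q)$ is the least weight of an odd permutation supported by the digraph. Every odd permutation contains an even cycle, and every even cycle is itself an odd permutation. □

**Corollary 3.** *Given an undirected graph and vertices $s_1,t_1,s_2,t_2$, we can find in deterministic polynomial time vertex-disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$ of least total length, or determine that none exist.*

**Proof.** By attaching new edges of length zero, we may assume that the terminals are four distinct, nonadjacent vertices of degree 1. Index $L$ by the other vertices, called *ordinary*, and by two new symbols 1 and 2. The diagonal entries are 1. An edge $uv$ of length $w$ between ordinary vertices gives $L_{uv}=L_{vu}=z^wx_{uv}$. The edge at $s_i$ gives an entry of the same form in row $i$, and the edge at $t_i$ gives one in column $i$. This matrix is read-2.

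Consider a permutation that moves both 1 and 2 and has a nonzero term. It consists of two disjoint paths from $\{s_1,s_2\}$ to $\{t_1,t_2\}$, together with cycles of ordinary vertices. The paths have the required pairing exactly when 1 and 2 lie in different cycles of the permutation. Put
$$q=(1-\chi_{11})(1-\chi_{22})\Bigl(1+N+\operatorname{inv}+\sum_u\chi_{uu}+\sum_{u<v}\chi_{uv}\chi_{vu}\Bigr),\tag{6.1}$$
where $u$ and $v$ range over ordinary vertices.

Suppose $\sigma$ has a cycle of three or more vertices, all ordinary. Reverse the one that contains the least vertex among all such cycles. This is an involution without fixed points, and it preserves both $q(\sigma)$ and the term of $\sigma$. All such permutations therefore cancel.

For the other permutations, the last factor of (6.1) is congruent to 1 plus the number of cycles through 1 or 2. It is odd exactly when the pairing is the required one. Hence $L_q$ is the sum, over all required pairs of paths, of
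$$\prod_{e\text{ on the paths}}z^{w(e)}x_e\;\cdot\;\sum_\mu\prod_{e\in\mu}z^{2w(e)}x_e^2,\tag{6.2}$$
where $\mu$ ranges over all matchings that avoid the paths, including the empty one. All these monomials are distinct. So $\nu(L_q)$ is the least total length. □

**Corollary 4.** *For fixed $d$, a shortest cycle through $d$ specified edges of an undirected graph can be found in deterministic polynomial time.*

**Proof.** Let $L$ be the symmetric matrix with 1's on the diagonal and with entries $z^wx_{uv}$ for the edges. Let the specified edges be $u_1v_1,\dots,u_dv_d$, and put
$$q=\chi_{u_1v_1}(1-\chi_{v_1u_1})\prod_{i=2}^d(\chi_{u_iv_i}+\chi_{v_iu_i}).$$
Then $q(\sigma)$ is odd exactly when $\sigma$ uses each specified edge in just one direction, and uses the first from $u_1$ to $v_1$.

As before, reversal cancels every permutation having a cycle of three or more vertices that avoids $u_1$. In the permutations that remain, all specified edges lie on the cycle through $u_1$. The sum therefore has the form (6.2), with cycles in place of pairs of paths. □

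The method has limits. The constant $n$ in Theorem 2 comes from a limiting argument, and we give no explicit bound on it or on the exponent of the running time. The regular point is used to make the array integral, so Corollary 1 does not cover nonbipartite graphs with arbitrary weights. And since $d$ must be fixed, the method does not solve the exact matching problem.

**7. A brief history.** The existence versions of Corollaries 2 and 3 were first settled by structural graph theory. Seymour [19] was among those who did so for two disjoint paths. Robertson, Seymour and Thomas [18] and McCuaig [15] did so for even directed cycles, by characterizing the bipartite graphs that have Pfaffian orientations. The book of Lovász and Plummer [14] gives the background on such orientations.

The shortest versions were solved much later, by algebra and with random choices. Björklund and Husfeldt [3] found shortest two disjoint paths by computing permanents modulo 4, extending a technique of Valiant [21]. Björklund, Husfeldt and Kaski [4] found shortest even cycles by comparing a permanent with a determinant. Randomized algorithms for cycles through specified elements are due to Björklund, Husfeldt and Taslaman [5] and to Wahlström [23]. The use of odd permutations and of cancellation by reversal in section 6 comes from these papers. I know of no earlier deterministic polynomial-time algorithm for the problems of Corollaries 2 and 3, or for that of Corollary 4 with $d\ge3$.

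Randomized algorithms for matchings with weight constraints go back to Mulmuley, Vazirani and Vazirani [16]. Goel [10] recently derived deterministic subexponential algorithms for exact and group-constrained matching from lower bounds for the permanent. Pant and Singh [17] used the quadratic crossing polynomial of section 5 to recognize Pfaffian graphs in randomized polynomial time, leaving the deterministic question open. On the algebraic side, Aravind and Joglekar [2] listed identity testing for read-2 determinants as open. Chatterjee, Ghosh, Gurjar and Raj [6] gave a deterministic test for equality of two determinants whose coefficient matrices have rank one.

Several ideas in sections 1–4 have precedents. Geelen [9] computed the rank of a Tutte matrix by local changes guided by an auxiliary potential. Shifting a polynomial so that a monomial with few variables appears is a method of Shpilka and Volkovich [20] and of Agrawal, Saha and Saxena [1]. Counting the parameters of a restriction to a few variables, as in (1.3), is in the spirit of Kalorkoti's formula bound [12]. The rank bound for multiples of $\prod(w_j-y_j)$, used in Lemma 2, appears in work of Forbes, Shpilka, Tzameret and Wigderson [8]. Finiteness up to increasing maps of the subscripts goes back to Cohen [7] and was developed by Hillar and Sullivant [11]. The new ingredient here is Theorem 2, with its decreasing noise thresholds, which controls the order of a polynomial and not only its vanishing.
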